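\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}

\title[Branch points of planar frequency $\neq 2$]{Higher order asymptotics of area-minimizing currents at branch points of planar frequency $\neq 2$: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Krummel and Wickramasekera proved that an $n$-dimensional area-minimizing current has a unique non-zero cylindrical tangent function, approached at a power rate, at $\cH^{n-2}$-a.e.\ branch point of planar frequency $\neq 2$. We give a short proof of this theorem. It needs no height bound relative to harmonic graphs, no fine blow-ups and no excess decay lemma. These are replaced by one inequality for the Weiss energy of a multi-valued function, proved by induction on the number of values, and by a count of dyadic cubes. The proof also shows that, among the branch points with power decay to a tangent plane, the exceptional points form a set of Hausdorff dimension at most $n-3$.
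\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $n,m\geq 2$ and $T$ is an $n$-dimensional locally area-minimizing rectifiable current without boundary in an open set $U\subset\R^{n+m}$. A singular point of $T$ is a \emph{branch point} if some tangent cone there is supported on a plane. Let $\cB$ be the set of branch points $Z$ for which there is an $n$-dimensional subspace $P_Z$ such that
\[
I(Z,\rho)=\rho^{-n}\int_{\mathbf B_\rho(Z)}\op{dist}^2(X,Z+P_Z)\,d\|T\|(X)
\]
is $O(\rho^{2\alpha})$ as $\rho\to0$, for some $\alpha>1$. Then $P_Z$ is the unique tangent plane at $Z$, and the density $\Theta(T,Z)$ is an integer. The order of contact between $T$ and $Z+P_Z$ is the \emph{planar frequency} $\cN(Z)=\cN_{T,\mathrm{Pl}}(Z)$ of \cite{KW1}. We study the leading term of $T$ over its tangent plane at points of
\[
\cB^{(\neq2)}=\{Z\in\cB:\cN(Z)\neq2\}.
\]

\subsection{Historical context}
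Almgren \cite{Alm} showed that the singular set of $T$ has dimension at most $n-2$. For $n=2$, the local structure of $T$ at a branch point was determined by Chang \cite{Ch} and Micallef--White \cite{MW}. For general $n$, uniqueness of tangent cones at $\cH^{n-2}$-a.e.\ point was proved by Krummel--Wickramasekera \cite{KW1,KW2} and, independently, by De~Lellis--Minter--Skorobogatova \cite{DMS}. By \cite{KW2}, $\cH^{n-2}$-a.e.\ branch point belongs to $\cB$.

The next term of the expansion was found in \cite[Theorem~1.8]{KW3} for planar frequency $\neq2$, and in \cite{KW4}, relative to a center manifold, for planar frequency $\geq2$. Both proofs use Simon's blow-up method \cite{Si}, as extended to higher multiplicity in \cite{Wi,KW0}. In \cite[Sections~4--10]{KW3} this involves a height bound relative to unions of harmonic graphs, a graphical representation over a model function whose sheets may nearly coincide, non-concentration estimates, the classification and decay of fine blow-ups, and an excess decay lemma with several scales.

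\subsection{The present work}
We do not compare $T$ with a model function. We follow the single number $\rho^{-2\alpha}I(Z,\rho)$. Up to a small error it is a convex function of $\log\rho$, and its derivative $W$ is an energy of Weiss type \cite{We}. The expansion follows once $W$ is known to decay like a power of $\rho$. This decay is obtained in three steps.
\begin{itemize}
\item[(1)] At each scale we replace $T$ by a continuous multi-valued function $w$ that minimizes a slightly penalized Dirichlet energy. The error is a power of the scale, and is therefore harmless.
\item[(2)] We bound $W$ by the squared $L^2$ norms of $x\cdot Dw-\alpha w$ and of the derivatives of $w$ in any $n-2$ orthonormal directions (Theorem~\ref{loj}).
\item[(3)] It follows that, at each scale, the points where $W$ fails to drop by a fixed factor lie near an $(n-3)$-dimensional plane. Counting cubes then shows that, outside a small set, $W$ drops at a positive proportion of scales.
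\end{itemize}

\subsection{Statement of the main theorem}
Let $\cA_q(P^\perp)$ denote the space of unordered $q$-tuples in $P^\perp$, let $\eta_{Z,\rho}(X)=(X-Z)/\rho$, and let $\mathbf C_\rho(Z,P_Z)$ be the cylinder of radius $\rho$ over $Z+P_Z$ centered at $Z$. As in \cite{KW1}, $T$ is restricted to a small fixed ball about $Z$ before one integrates over such cylinders.\footnote{Under \cite[Hypothesis~1.4]{KW3} this restriction changes nothing at $\cH^{n-2}$-a.e.\ branch point of density $q$. There the decay estimate of \cite[Theorem~1.1(II)]{KW1} holds up to a fixed scale, and it confines the support to a thin cone about $Z+P_Z$.}
A \emph{tangent function} at $Z\in\cB$ is a limit in $L^2_{\rm loc}(P_Z)$, along some sequence $\rho\to0$, of Almgren's Lipschitz approximations of $\eta_{Z,\rho\#}T$ divided by
\[
\widehat E(Z,\rho)=\Big(\frac1{\omega_n\rho^{n+2}}\int_{\mathbf C_\rho(Z,P_Z)}\op{dist}^2(X,Z+P_Z)\,d\|T\|\Big)^{1/2}.
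\]

\begin{theorem}\label{main}
There is a set $\Sigma$ of Hausdorff dimension at most $n-3$, empty if $n=2$, with the following property. Let $Z\in\cB^{(\neq2)}\setminus\Sigma$, $q=\Theta(T,Z)$ and $\alpha=\cN(Z)$. Then there is a non-zero locally Dirichlet energy minimizing function $\varphi=\varphi^{(Z)}:P_Z\to\cA_q(P_Z^\perp)$, homogeneous of degree $\alpha$, such that:
\begin{itemize}
\item[(i)] $\alpha=\ell_Z/q_Z$ for relatively prime positive integers $\ell_Z,q_Z$ with $q_Z\leq q$;
\item[(ii)] in suitable orthonormal coordinates, $\varphi$ is a superposition, with positive integer multiplicities, of distinct functions each of which is either the single-valued zero function or a $q_Z$-valued function $\op{Re}(c\,(x_1+ix_2)^\alpha)$ with $c\in\mathbb C^m\setminus\{0\}$;
\item[(iii)] the normalization $\omega_n^{1/2}\varphi/\|\varphi\|_{L^2(B_1)}$ is the unique tangent function of $T$ at $Z$;
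\item[(iv)] writing $\varphi(x)=\sum_{l=1}^q\llbracket\varphi_l(x)\rrbracket$, there are $\mu_Z\in(0,1)$ and $\rho_Z,C_Z>0$ such that for all $\rho\in(0,\rho_Z]$
\begin{multline*}
\rho^{-n}\int_{\mathbf C_\rho(Z,P_Z)}\op{dist}^2(X,Z+\op{spt}\op{graph}\varphi)\,d\|T\|(X)\\
+\rho^{-n}\int_{B_\rho}\sum_{l=1}^q\op{dist}^2(Z+x+\varphi_l(x),\op{spt}T)\,dx\leq C_Z\,\rho^{2\alpha+2\mu_Z}.
\end{multline*}
\end{itemize}
In particular, {\rm(i)--(iv)} hold at $\cH^{n-2}$-a.e.\ branch point of planar frequency $\neq2$.
\end{theorem}

The last assertion is \cite[Theorem~1.8]{KW3}. The bound $n-3$ appears to be new. The same proof gives the following information on the branch set.

\begin{corollary}\label{structure}
{\rm(a)} $\cB^{(\neq2)}$ is countably $(n-2)$-rectifiable, and hence has Hausdorff dimension at most $n-2$.

{\rm(b)} Let $K\subset\cB$ be a compact set of points of density $q$, on which $I(Z,\rho)=O(\rho^{2\alpha'})$ holds uniformly for some $\alpha'>1$. Then $K\cap\{\cN<2\}$ is a finite union of pairwise disjoint, locally compact, countably $(n-2)$-rectifiable sets of locally finite $\cH^{n-2}$ measure.
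\end{corollary}

Part (a) contains \cite[Theorem~1.7]{KW3}. Part (b) is the decomposition of \cite[Theorem~1.10]{KW3}, with the uniform decay furnished by \cite[Theorem~1.1(II)]{KW1} taken as a hypothesis. The topological criterion \cite[Theorem~1.12]{KW3} is a separate result, and we do not reprove it.

\subsection{Related methods: a brief comparison}
Several ingredients come from earlier work.

The Weiss energy, and the variation orthogonal to an axis used in Theorem~\ref{loj}, occur in \cite[Section~6]{KW3}, following \cite{Si,KW0}. There they lead to estimates in terms of the distance to a model function. The role of the condition $\alpha\neq2$ in controlling nearby tangent planes was also observed in \cite{KW3}. Comparing monotonicity formulas at two points to control a directional derivative is a device from \cite{NV,DMSV}.

Step (3) follows the scheme used by Franceschini--Serra \cite{FS} for the thin obstacle problem, which in turn builds on \cite{FRS}. They also alternate between decay and closeness to an $(n-3)$-plane, and count the scales of each kind. The covering itself is of Cheeger--Naber type \cite{CN}.

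The penalization in step (1) is in the spirit of \cite{Ek,CL}, and H\"older estimates for multi-valued almost minimizers go back to \cite{GZ}. The choice of truncation level in Lemma~\ref{almost} resembles the self-improvement arguments of \cite{Le}.

The main new ingredient is the inductive estimate of Lemma~\ref{angular}, which needs no closeness or separation hypothesis. No result of \cite{KW0,KW3,KW4} is used.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} lists the results we quote. Sections~\ref{sec:approx}, \ref{sec:weiss} and \ref{sec:decay} carry out steps (1), (2) and (3). Theorem~\ref{main} and Corollary~\ref{structure} are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

We write $B_\rho(x)$ for balls in $\R^n$, with $B_\rho=B_\rho(0)$, and $\mathbf B_\rho(Z)$ for balls in $\R^{n+m}$.

\subsection{Multi-valued functions}
Let $\cG$ be the usual metric on $\cA_q=\cA_q(\R^m)$. For $w=\sum_l\llbracket w_l\rrbracket$ and single-valued $g$, put $w-g=\sum_l\llbracket w_l-g\rrbracket$ and $w_a=\frac1q\sum_lw_l$. Differential operators act on each value, and products are summed over the values; for instance $w\cdot D_iw=\sum_lw_l\cdot D_iw_l$. For a scalar linear operator $L$ of order at most one,
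\begin{equation}\label{split}
\begin{gathered}
|Lw|^2=q|Lw_a|^2+|L(w-w_a)|^2,\\
\cG(v,w)^2=q|v_a-w_a|^2+\cG(v-v_a,w-w_a)^2 .
\end{gathered}
\end{equation}
We use the Sobolev calculus of \cite{DS1} (chain rules, traces, compact embedding, lower semicontinuity, existence of minimizers), and the following standard facts. The constants depend only on $n,m,q$.
\begin{itemize}
\item[(F1)] Let $B$ be a ball, $v\in W^{1,2}(B,\cA_q)$, and $M$ the maximal function of $|Dv|\mathbf 1_B$. For each $\lambda>0$ there is $v_\lambda$ with $\op{Lip}v_\lambda\leq C\lambda$ and $v_\lambda=v$ a.e.\ on $B\cap\{M\leq\lambda\}$ \cite[Theorem~1.7 and the proof of Proposition~4.4]{DS1}.
\item[(F2)] There is $\kappa>0$ with $(n-2)\kappa<1$ such that every minimizer $v$ of the Dirichlet energy in $B_\rho$ with trace in $W^{1,2}(\partial B_\rho)$ satisfies $\int_{B_\rho}|Dv|^2\leq\kappa\rho\int_{\partial B_\rho}|D_{\rm tan}v|^2$ \cite[Proposition~3.10]{DS1}.
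\item[(F3)] Given $g_0,g_1\in W^{1,2}(\partial B_1,\cA_q)$ and small $\varepsilon>0$, there is a function on $B_1\setminus B_{1-\varepsilon}$ with outer trace $g_1$, inner trace $g_0(\cdot/(1-\varepsilon))$, and energy at most
\[
C\int_{\partial B_1}\varepsilon\big(|Dg_0|^2+|Dg_1|^2\big)+\varepsilon^{-1}\cG(g_0,g_1)^2
\]
\cite[Lemma~2.15]{DS1}.
\item[(F4)] Outside a closed singular set of dimension at most $n-2$, a local minimizer is locally a superposition of harmonic functions, any two of which are identical or nowhere equal \cite[Theorem~0.11]{DS1}.
\item[(F5)] The graph $\mathbf G_v$ of a Lipschitz function $v:B\to\cA_q$ is a rectifiable current without boundary in $B\times\R^m$. If $\op{Lip}v$ is small, its mass differs from $q|B|+\frac12\int_B|Dv|^2$ by at most $C(\op{Lip}v)^2\int_B|Dv|^2$ \cite[Theorem~2.1 and Corollary~3.3]{DS2}.
\end{itemize}

\subsection{Points with a given order of contact}
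Fix an integer $q\geq2$ and a real number $\alpha>1$, and put
\[
h(Z,\rho)=\rho^{-2\alpha}I(Z,\rho).
\]

\begin{definition}
For $A\in\mathbb N$, let $\cZ=\cZ_\alpha(A)$ be the set of $Z\in\cB$ such that $\Theta(T,Z)=q$, $|Z|\leq A$, $\mathbf B_{2/A}(Z)\subset U$, and
\[
h(Z,\rho)\leq A,\qquad \|T\|(\mathbf B_\rho(Z))\leq(q+\tfrac12)\,\omega_n\rho^n\qquad\text{for all }\rho\in(0,1/A].
\]
\end{definition}

Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n,m,q,\alpha$. Constants implicit in $O(\cdot)$, and the meaning of ``$k$ large'', may also depend on $A$, but not on the point $Z\in\cZ$.

Given $Z\in\cZ$ and $k\in\mathbb N$, identify $P_Z$ with $\R^n$ and $P_Z^\perp$ with $\R^m$. Let $T_k$ be the restriction of $\eta_{Z,2^{-k}\#}T$ to $B_6\times B^m_6$, and put
\[
E=2^{-(\alpha-1)k}.
\]

\begin{lemma}\label{lip}
There is $\varsigma=\varsigma(n,m,q)\in(0,1)$ such that the following holds for large $k$. The current $T_k$ has no boundary in $B_6\times\R^m$, projects to $q\llbracket B_6\rrbracket$ (suitably oriented), and is supported within distance $O(E)$ of $\R^n$. There are a function $f_k:B_6\to\cA_q$ and a closed set $K_k\subset B_6$ such that $T_k=\mathbf G_{f_k}$ over $K_k$ and
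\begin{gather*}
\op{Lip}f_k=O(E^\varsigma),\qquad \sup|f_k|+\|Df_k\|_{L^2(B_6)}=O(E),\\
|B_6\setminus K_k|+\|T_k\|((B_6\setminus K_k)\times\R^m)=O(E^{2+\varsigma}).
\end{gather*}
\end{lemma}

\begin{proof}
We apply three standard estimates in successively smaller regions.

The height of a stationary varifold over a plane is bounded in the interior by a constant times its $L^2$ norm \cite[7.5(6)]{All}. This gives the bound $O(E)$ on the height. By the compactness and constancy theorems and the mass bounds, the rescaled currents tend to $q\llbracket\R^n\rrbracket$, uniformly in $Z$. This gives the projection.

By the reverse Poincar\'e inequality (see \cite[Lemma~3.7]{KW1}), the mass excess $e$ in a smaller cylinder is at most a constant times the squared $L^2$ height. So $e=O(E^2)$.

Finally, Almgren's approximation theorem (\cite[Corollary~3.29]{Alm}, \cite[Theorem~2.4]{DS3}) provides a function with Lipschitz constant at most $Ce^{\varsigma/2}$ and energy at most $Ce$. Its graph equals the current except over a set whose measure, and the mass above which, are at most $Ce^{1+\varsigma/2}$. Truncating its values at height $O(E)$ gives $f_k$.
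\end{proof}

We write $u_k=f_k/E$.

\subsection{Planar frequency}
Let $N_Z(\rho)$ be the planar frequency function of $T$ at $Z$ relative to $P_Z$ \cite[Definition~4.1]{KW1}. It is a ratio of weighted integrals of squared tilt and squared height. We need only the following statements, and only in Section~\ref{sec:proof}.

\begin{theorem}[{\cite[Theorem~1.1]{KW2}; \cite[Theorem~4.4, Corollaries~5.3 and 5.5]{KW1}}]\label{freq}
$\cH^{n-2}$-a.e.\ branch point lies in $\cB$. For $Z\in\cB$, the limit $\cN(Z)=\lim_{\rho\to0}N_Z(\rho)$ exists in $(1,\infty)$. On each set $\cZ_{\alpha'}(A')$ with $\alpha'>1$, the function $\cN$ is upper semicontinuous, and
\[
\frac12\Big(\frac\sigma\rho\Big)^{(1+\omega(\rho))N_Z(\rho)-1}\leq\frac{\widehat E(Z,\sigma)}{\widehat E(Z,\rho)}\leq2^{\cN(Z)+2}\Big(\frac\sigma\rho\Big)^{\cN(Z)-1}\quad\text{for }0<\sigma\leq\rho\leq\rho_0 .
\]
Here $\rho_0>0$ and the function $\omega$ do not depend on the point of that set, and $\omega(\rho)\to0$ as $\rho\to0$.
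\end{theorem}

For small $\rho$, the height bound gives $I(Z,\rho)\leq\omega_n\rho^2\widehat E(Z,\rho)^2\leq2^nI(Z,2\rho)$. Hence for each $Z\in\cB$ and $\varepsilon>0$ there is $A$ with
\begin{equation}\label{growth}
A^{-1}\rho^{2\cN(Z)+\varepsilon}\leq I(Z,\rho)\leq A\rho^{2\cN(Z)}\qquad\text{for all }\rho\in(0,1/A].
\end{equation}

\section{Approximation of an area-minimizing current by penalized Dirichlet energy minimizers}\label{sec:approx}

The induction in Section~\ref{sec:weiss} requires a class of functions that is compact under uniform convergence, and closed under subtracting the average and passing to a summand. In this section we introduce such a class and show that it approximates $T$ with a power error.

\subsection{$\Lambda$-minimizers}
Let $\Omega$ be a bounded open subset of $\R^n$, or a finite cover of one. In a cover, a ball means a lift of a Euclidean ball.

\begin{definition}
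Let $\Lambda\geq0$. A function $w\in W^{1,2}(\Omega,\cA_q)$ is a \emph{$\Lambda$-minimizer} if
\[
\int_B|Dw|^2\leq\int_B|Dv|^2+\Lambda\int_B\cG(v,w)
\]
whenever $B\Subset\Omega$ is a ball and $v\in W^{1,2}(B,\cA_q)$ has the same trace as $w$.
\end{definition}

\begin{lemma}\label{basic}
Let $w$ be a $\Lambda$-minimizer in $\Omega$.
\begin{itemize}
\item[(a)] We have $|\Delta w_a|\leq\Lambda$. For compactly supported Lipschitz functions $\zeta$ and vector fields $\xi$, summing over repeated indices,
\begin{align}
\Big|\int\zeta|Dw|^2+D_i\zeta\;w\cdot D_iw\Big|&\leq\Lambda\int|\zeta||w|,\label{outer}\\
\Big|\int|Dw|^2\op{div}\xi-2D_i\xi^j\,D_iw\cdot D_jw\Big|&\leq\Lambda\int|\xi||Dw|.\label{inner}
\end{align}
\item[(b)] The functions $w-w_a$ and $w-\ell$, for $\ell$ affine, are $\Lambda$-minimizers. If $w$ is a superposition of $W^{1,2}$ functions, each of them is a $\Lambda$-minimizer.
\item[(c)] There is $\beta=\beta(n,m,q)\in(0,1)$ such that for $\Omega'\Subset\Omega$
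\[
\|w\|_{W^{1,2}(\Omega')}+\|w\|_{C^{0,\beta}(\Omega')}\leq C_{\Omega',\Omega}\big(\|w\|_{L^2(\Omega)}+\Lambda\big).
\]
\item[(d)] If $w_j$ are $\Lambda_j$-minimizers, bounded in $L^2(\Omega)$, and $\Lambda_j\to0$, then a subsequence converges locally uniformly to a local minimizer of the Dirichlet energy.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Compare $w$ with $w-tg$, $(1+t\zeta)w$ and $w(x+t\xi(x))$, for smooth $g,\zeta,\xi$ supported in a ball, and let $t\to0^\pm$. A partition of unity and mollification give the general case.

(b) If $v$ competes with $w-w_a$, compare $w$ with $v-(v_a-w_a)$ and use \eqref{split}. Subtracting $\ell$ changes the energy in a ball by an amount that depends only on the trace. For a summand, modify it and keep the other summands fixed.

(c) The energy bound follows from \eqref{outer}, with $\zeta$ the square of a cutoff. Let $D(\rho)=\int_{B_\rho(x)}|Dw|^2$, and let $v$ minimize the energy in $B_\rho(x)$ with the trace of $w$. The function $\cG(v,w)$ has zero trace and gradient at most $|Dv|+|Dw|$, so its integral is at most $C\rho^{1+n/2}D(\rho)^{1/2}$. By (F2), for a.e.\ $\rho$,
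\[
D\leq\kappa\rho D'+C\Lambda\rho^{1+n/2}D^{1/2}.
\]
Choose $\beta\in(0,1)$ with $(n-2+2\beta)\kappa<1$. Young's inequality then gives
\[
(\rho^{2-n-2\beta}D)'\geq-C\Lambda^2\rho^{3-2\beta}.
\]
Integrate, and apply Morrey's lemma to the functions $\cG(w,a)$, $a\in\cA_q$.

(d) By (c), a subsequence converges locally uniformly to some $\varphi\in W^{1,2}_{\rm loc}$. Fix a center. By Fatou's lemma, for a.e.\ radius a further subsequence has bounded energy on the corresponding sphere. We rescale this sphere to $\partial B_1$.

Let $v$ compete with $\varphi$ in $B_1$. Shrink $v$ to $B_{1-\varepsilon}$ and join it to the trace of $w_j$ using (F3). The resulting competitors are bounded in $W^{1,2}$, so the penalty tends to zero. Hence
\[
\int_{B_1}|D\varphi|^2\leq\liminf_j\int_{B_1}|Dw_j|^2\leq\int_{B_1}|Dv|^2+C'\varepsilon,
\]
with $C'$ independent of $\varepsilon$. Let $\varepsilon\to0$.
\end{proof}

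\subsection{Approximation of the current}
Fix $Z\in\cZ$ and a large $k$, and write $f=f_k$.

\begin{lemma}\label{almost}
There is $\sigma=\sigma(n,m,q)\in(0,\varsigma/4]$ such that
\[
\int_{B_6}|Df|^2\leq\int_{B_6}|Dv|^2+O(E^{2+\sigma}),
\]
uniformly for all $v\in W^{1,2}(B_6,\cA_q)$ that equal $f$ outside $B_4$.
\end{lemma}

\begin{proof}
We may assume $\int|Dv|^2\leq\int|Df|^2=O(E^2)$. Let $g=|Dv|\mathbf 1_{B_6}$, let $M$ and $v_\lambda$ be as in (F1), and put $d(\lambda)=|\{M>\lambda\}|$. Since $g\leq M$ a.e.,
\begin{equation}\label{trunc}
\int|Dv_\lambda|^2\leq\int|Dv|^2-\int_{\{g>\lambda\}}g^2+C\lambda^2d(\lambda).
\end{equation}
Let $\lambda_0=E^{\varsigma/2}$ and $\lambda_1=E^{\varsigma/4}$. We claim that some $\lambda\in[\lambda_0,\lambda_1]$ satisfies
\begin{equation}\label{level}
\int|Dv_\lambda|^2\leq\int|Dv|^2+O(E^{2+\sigma}).
\end{equation}

By \eqref{trunc} this is clear unless $\int_{\{g>\lambda\}}g^2\leq C\lambda^2d(\lambda)$ throughout $[\lambda_0,\lambda_1]$, so assume the latter. Put $\Psi(\lambda)=\int_\lambda^\infty t\,d(t)\,dt$. The weak-type inequality $t\,d(t)\leq C\int_{\{g>t/2\}}g$ and Fubini's theorem give, a.e.\ in $[\lambda_0,\lambda_1]$,
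\[
\Psi(\lambda)\leq2\lambda^2d(\lambda)+C\int_{\{g>\lambda\}}g^2\leq C_*\lambda^2d(\lambda)=-C_*\lambda\Psi'(\lambda),
\]
with $C_*=C_*(n,m,q)\geq1$. Also $\Psi(\lambda_0)\leq\|M\|_{L^2}^2=O(E^2)$. Therefore
\[
\lambda_1^2d(\lambda_1)\leq3\Psi(\lambda_1/2)\leq3(2\lambda_0/\lambda_1)^{1/C_*}\Psi(\lambda_0)=O(E^{2+\sigma}),\qquad\sigma=\frac{\varsigma}{4C_*}.
\]
So \eqref{level} holds with $\lambda=\lambda_1$, and the claim is proved.

Take $\lambda$ as in \eqref{level}. Outside $B_5$ we have $M\leq\sup|Df|+C\int_{B_4}g=O(E^\varsigma)<\lambda$, so $v_\lambda=f$ there. Thus $\mathbf G_{v_\lambda}-\mathbf G_f$ is a cycle with compact support in $B_6\times B_6^m$. Minimality of $T$ gives $\mathbf M(T_k)\leq\mathbf M(T_k-\mathbf G_f+\mathbf G_{v_\lambda})$, and hence
\[
\mathbf M(\mathbf G_f)\leq\mathbf M(\mathbf G_{v_\lambda})+2\,\mathbf M(T_k-\mathbf G_f)=\mathbf M(\mathbf G_{v_\lambda})+O(E^{2+\varsigma}).
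\]
By (F5), $\int|Df|^2\leq\int|Dv_\lambda|^2+O(E^{2+\varsigma/2})$. Now apply \eqref{level}.
\end{proof}

Put $\gamma=(\alpha-1)\sigma/8$, so that $2^{-2\gamma k}=E^{\sigma/4}$.

\begin{theorem}\label{approx}
For $Z\in\cZ$ and large $k$ there is a $\Lambda$-minimizer $w=w_k$ in $B_4$ such that
\begin{equation}\label{close}
\|w\|_{W^{1,2}(B_4)}=O(1),\qquad\Lambda+\|\cG(w,u_k)\|_{L^2(B_3)}=O(2^{-2\gamma k}).
\end{equation}
Moreover, let $Z'\in\cZ$ with $|Z'-Z|\leq2^{-k-1}$, and let $z$ be the projection of $2^k(Z'-Z)$ to $P_Z$. Then there is an affine function $\ell$ with coefficients $O(1)$, equal to zero if $Z'=Z$, such that
\begin{equation}\label{heights}
h(Z',2^{-k}\rho)=\rho^{-n-2\alpha}\int_{B_\rho(z)}|w-\ell|^2+O(2^{-2\gamma k})\qquad\text{for }\rho\in[\tfrac18,2].
\end{equation}
\end{theorem}

\begin{proof}
Let $\Lambda=E^{\sigma/2}$. By the direct method, choose $w$ to minimize
\[
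\int_{B_6}|Dw|^2+\Lambda\,\cG(w,u_k)
\]
among functions equal to $u_k$ outside $B_4$. By the triangle inequality, $w$ is a $\Lambda$-minimizer in $B_4$. Comparison with $u_k$, followed by Lemma~\ref{almost} with $v=Ew$, gives
\[
\Lambda\int\cG(w,u_k)\leq\int|Du_k|^2-\int|Dw|^2\leq O(E^\sigma)=O(\Lambda^2).
\]
In particular $\int|Dw|^2=O(1)$. So $\|w\|_{L^2}=O(1)$ by Poincar\'e's inequality, and $\sup_{B_3}|w|=O(1)$ by Lemma~\ref{basic}(c). Since $u_k$ is also bounded, $\int_{B_3}\cG(w,u_k)^2=O(\Lambda)$. This proves \eqref{close}.

By the height bounds at $Z$ and at $Z'$, $\op{spt}T_k$ lies within $O(E)$ of both $\R^n$ and the plane $\eta_{Z,2^{-k}}(Z'+P_{Z'})$. It also projects onto $B_6$. So the second plane is the graph of $E\ell$, with $\ell$ as stated.

The left side of \eqref{heights} is $\rho^{-n-2\alpha}E^{-2}$ times the $\|T_k\|$-integral of the squared distance to this plane over $\mathbf B_\rho(2^k(Z'-Z))$. On $\op{spt}T_k$, this ball lies between the cylinders over $B_{\rho-O(E)}(z)$ and $B_\rho(z)$. Lemma~\ref{lip} and the area formula therefore give \eqref{heights} with $u_k$ in place of $w$ and with error $O(E^\varsigma)$. Now use \eqref{close}.
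\end{proof}

\section{A priori estimates for the Weiss energy}\label{sec:weiss}

This section concerns functions only. Its main result, Theorem~\ref{loj}, bounds the Weiss energy quadratically by the failure of $w$ to be homogeneous and cylindrical. We write $x=(re^{i\theta},y)\in\R^2\times\R^{n-2}$ and
\[
Xw=x\cdot Dw-\alpha w,\qquad Yw=r\partial_rw-\alpha w=Xw-y\cdot D_yw .
\]

\subsection{Monotonicity}
For a $\Lambda$-minimizer $w$ in $B_3$ and $\rho\in[\frac18,2]$, put $\zeta=(\rho^2-|x|^2)_+$ and
\[
\mathsf H(\rho)=\rho^{-n-2\alpha}\int_{B_\rho}|w|^2,\qquad
\mathsf D(\rho)=\int\zeta|Dw|^2,\qquad
\mathsf W=\rho^{-n-2\alpha}\mathsf D-2\alpha\mathsf H .
\]
Let $\cR=\Lambda(\Lambda+\|w\|_{W^{1,2}(B_3)})$, and write $a\simeq b$ if $|a-b|\leq C\cR$.

\begin{lemma}\label{weiss}
We have
\begin{equation}\label{mono}
\mathsf W\simeq\rho\mathsf H'=2\rho^{-n-2\alpha}\int_{B_\rho}w\cdot Xw,\qquad
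\rho\mathsf W'\simeq4\rho^{-n-2\alpha}\int_{B_\rho}|Xw|^2 .
\end{equation}
Consequently,
\begin{equation}\label{convex}
\mathsf H(2)-2\mathsf H(1)+\mathsf H(\tfrac12)\geq c\int_{B_1}|Xw|^2-C\cR .
\end{equation}
\end{lemma}

\begin{proof}
The formula for $\mathsf H'$ follows from $\mathsf H(\rho)=\int_{B_1}\rho^{-2\alpha}|w(\rho x)|^2dx$. From \eqref{outer}, and from \eqref{inner} with $\xi=\zeta x$, we get
\[
\mathsf D\simeq2\int_{B_\rho}w\cdot(x\cdot Dw),\qquad
\rho\mathsf D'=2\rho^2\int_{B_\rho}|Dw|^2\simeq n\mathsf D+4\int_{B_\rho}|x\cdot Dw|^2 .
\]
The first relation gives $\mathsf W\simeq\rho\mathsf H'$. Together they give
\[
\rho^{1+n+2\alpha}\mathsf W'\simeq4\int_{B_\rho}\big(|x\cdot Dw|^2-\alpha w\cdot(x\cdot Dw)-\alpha w\cdot Xw\big)=4\int_{B_\rho}|Xw|^2 .
\]
Finally, the left side of \eqref{convex} is $\simeq\int_1^2(\mathsf W(\rho)-\mathsf W(\rho/2))\,d\rho/\rho$, so \eqref{convex} follows from \eqref{mono}.
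\end{proof}

\subsection{The angular energy}
For $t\in(0,1]$ and $N\in\mathbb N$, let
\[
U_t=\{(r,y):(r-1)^2+|y|^2<t^2/4\},\qquad\Omega_{t,N}=U_t\times(\R/2\pi N\mathbb Z).
\]
Thus $\Omega_{t,N}$ is the $N$-fold cover of a solid torus around the axis $\{r=0\}$. For a function $w$ on it, put
\[
Q_w(r,y)=\int_0^{2\pi N}\big(|\partial_\theta w|^2-\alpha^2|w|^2\big)\,d\theta,\qquad
F(w)^2=\int_{\Omega_{t,N}}|Yw|^2+|D_yw|^2 .
\]

\begin{lemma}\label{angular}
Let $0<t'<t\leq1$. Every $q$-valued $\Lambda$-minimizer $w$ in $\Omega_{t,N}$, $q\geq1$, satisfies
\[
\int_{U_{t'}}|Q_w|\,dr\,dy\leq C\big(F(w)^2+\Lambda^2\big),\qquad C=C(n,m,q,\alpha,N,t',t).
\]
\end{lemma}

\begin{proof}
We use induction on $q$, for all $N,t',t$ at once.

\emph{Step 1: the case $q=1$.} Here $|\Delta w|\leq\Lambda$. For $\lambda\in\frac1N\mathbb Z$, let $a(r,y)$ and $b(r,y)$ be the Fourier coefficients of $e^{i\lambda\theta}$ in $w$ and $\Delta w$. Since $r^2\Delta=(r\partial_r+\alpha)Y+\alpha^2+\partial_\theta^2+r^2\Delta_y$, we have
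\[
(\lambda^2-\alpha^2)a=(r\partial_r+\alpha)Ya+r^2\Delta_ya-r^2b .
\]
Let $\chi\in C_c^\infty(U_t,[0,1])$ equal $1$ on $U_{t'}$. Multiply by $\chi^2\bar a/r$ and integrate by parts over $U_t$. With $e=(|Ya|^2+|D_ya|^2+|b|^2)^{1/2}$, this gives
\[
|\lambda^2-\alpha^2|\int\chi^2|a|^2\leq C\int e^2+C\int\chi|a|\,e .
\]
The non-zero values of $|\lambda^2-\alpha^2|$ have a positive lower bound depending only on $\alpha$ and $N$. Hence
\[
|\lambda^2-\alpha^2|\int\chi^2|a|^2\leq C\int e^2\qquad\text{for every }\lambda .
\]
Sum over $\lambda$ and use Parseval's identity.

\emph{Step 2: splitting.} Let $q\geq2$. By \eqref{split}, Lemma~\ref{basic}(a),(b) and Step~1 applied to $w_a$, we may assume that $w_a=0$. Dividing $w$ and $\Lambda$ by a constant, we may also assume that $\|w\|_{L^2(\Omega_{t,N})}=1$. Put $t''=(t+t')/2$.

We claim that there is $\delta>0$, depending on the same parameters as $C$, with the following property. \emph{If $F(w)+\Lambda<\delta$, then the lift of $w$ to $\Omega_{t'',q!N}$ is a superposition of $W^{1,2}$ functions, each with fewer than $q$ values.}

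If not, take counterexamples $w_j$ with $F(w_j)+\Lambda_j\to0$. By Lemma~\ref{basic}(d), a subsequence converges locally uniformly to an average-free local minimizer $\varphi$. The derivatives of $r^{-\alpha}w_j$ in $(r,y)$ tend to zero in $L^2$, so $r^{-\alpha}\varphi$ depends only on $\theta$. Poincar\'e's inequality in $(r,y)$, applied to $r^{-\alpha}|w_j|$, gives
\[
1\leq C\big(\|w_j\|_{L^2(\Omega_{t',N})}+F(w_j)\big).
\]
So $\varphi\not\equiv0$.

The singular set of $\varphi$ is the product of $U_t$ with a set of angles. Since $U_t$ has dimension $n-1$, this set is empty by (F4). The distinct values of $\varphi$ therefore form a covering of $\Omega_{t,N}$ with at most $q$ sheets. There are at least two sheets, because $\varphi$ is non-zero and average-free. The covering becomes trivial on $\Omega_{t,q!N}$, where $\varphi$ consists of disjoint single-valued graphs with constant multiplicities. By uniform convergence, for large $j$ the values of $w_j$ on $\Omega_{t'',q!N}$ can be grouped according to the nearest of these graphs. This contradicts the choice of $w_j$ and proves the claim.

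\emph{Step 3: conclusion.} If $F(w)+\Lambda\geq\delta$, then Lemma~\ref{basic}(c) gives
\[
\int_{U_{t'}}|Q_w|\leq C(1+\Lambda)^2\leq C(1+\delta^{-1})^2(F(w)+\Lambda)^2 .
\]
Otherwise $w$ splits as in the claim, and the summands are $\Lambda$-minimizers. Both $Q$ and $F^2$ are additive under superposition, and lifting multiplies both by $q!$. Apply the induction hypothesis to each summand, with parameters $(q!N,t',t'')$, and add the results.
\end{proof}

\subsection{The main inequalities}

\begin{theorem}\label{loj}
Every $\Lambda$-minimizer $w$ in $B_3$ satisfies
\[
\mathsf H(\tfrac14)-\mathsf H(\tfrac18)\leq C\int_{B_{1/2}}\big(|Xw|^2+|D_yw|^2\big)+C\cR .
\]
\end{theorem}

\begin{proof}
By \eqref{mono}, the left side is at most $\mathsf W(\frac14)\log2+C\cR$. So, by \eqref{mono} again, it suffices to bound $\int_{B_\rho}w\cdot Xw$ from above for $\rho=\frac14$.

Taking $\xi=\zeta\,(x_1,x_2,0)$ in \eqref{inner} gives
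\[
\int_{B_\rho}\zeta|D_yw|^2-r^2|Dw|^2+2(x\cdot Dw)\cdot(r\partial_rw)\simeq0 .
\]
Substitute $r^2|Dw|^2=|r\partial_rw|^2+|\partial_\theta w|^2+r^2|D_yw|^2$, then $x\cdot Dw=Xw+\alpha w$ and $r\partial_rw=Yw+\alpha w$. The terms containing $w\cdot Yw$ cancel, leaving
\begin{multline*}
2\alpha\int_{B_\rho}w\cdot Xw\simeq\int_{B_\rho}\big(|\partial_\theta w|^2-\alpha^2|w|^2\big)\\
+\int_{B_\rho}\big(|Yw|^2-2Xw\cdot Yw+(r^2-\zeta)|D_yw|^2\big).
\end{multline*}
The last integral has the required bound, because $|Yw|\leq|Xw|+|D_yw|$ in $B_1$.

For the other integral, take a Whitney covering of $\{(r,y):r>0,\ r^2+|y|^2<\rho^2\}$ by balls with centers $(r_i,y_i)$ in this set and radii $r_i/4$, such that the doubled balls have bounded overlap. Rotating the balls and their doubles about the axis gives solid tori $A_i\subset A_i^*\subset B_{1/2}$. The function $w((0,y_i)+r_ix)$ is an $r_i^2\Lambda$-minimizer. Lemma~\ref{angular}, with $N=1$, $t'=\frac12$ and $t=1$, therefore gives
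\[
\int_{A_i\cap B_\rho}\big(|\partial_\theta w|^2-\alpha^2|w|^2\big)\,\chi_i\leq C\int_{A_i^*}\big(|Yw|^2+r_i^2|D_yw|^2+r_i^4\Lambda^2\big)
\]
for any measurable $\chi_i=\chi_i(r,y)$ with values in $[0,1]$. Let the $\chi_i$ be a partition of unity subordinate to the covering, and sum over $i$.
\end{proof}

The next lemma is the only estimate that requires $\alpha\neq2$. Put $X_zv=(x-z)\cdot Dv-\alpha v$.

\begin{lemma}\label{twopoint}
Let $\alpha\neq2$. If $w$ is a $\Lambda$-minimizer in $B_3$, $|z|\leq\frac12$ and $\ell$ is affine, then
\[
\int_{B_{1/2}}|z\cdot Dw|^2\leq C\int_{B_{1/2}}\big(|Xw|^2+|X_z(w-\ell)|^2\big)+C\Lambda^2 .
\]
\end{lemma}

\begin{proof}
All norms are in $L^2(B_{1/2})$. Let $\delta=\|Xw\|+\|X_z(w-\ell)\|+\Lambda$, and let $p$ be the affine function $X_z\ell$. Then
\[
z\cdot Dw+p=Xw-X_z(w-\ell),
\]
so it suffices to show that $\|p\|\leq C\delta$.

Let $g$ be the harmonic function in $B_{1/2}$ with the trace of $w_a$. It differs from $w_a$ by at most $C\Lambda$ in $W^{1,2}$. Taking averages, we get
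\[
\|Xg\|+\|z\cdot Dg+p\|\leq C\delta .
\]
Both functions on the left are harmonic, so their derivatives of order at most two at $0$ are bounded by $C\delta$. Now
\[
D(Xg)(0)=(1-\alpha)Dg(0),\qquad D^2(Xg)(0)=(2-\alpha)D^2g(0).
\]
Hence $|Dg(0)|+|D^2g(0)|\leq C\delta$, and therefore $|p(0)|+|Dp|\leq C\delta$.
\end{proof}

\section{Decay of the Weiss energy outside a small set}\label{sec:decay}

We now transfer the estimates of Section~\ref{sec:weiss} to the current and iterate them. Throughout this section $\alpha\neq2$. For $Z\in\cZ$, define
\[
a_k(Z)=h(Z,2^{-k})+2^{-\gamma k},\qquad W_k=a_{k-1}-a_k,\qquad\delta_k=W_k-W_{k+1}.
\]
The term $2^{-\gamma k}$ is included to absorb the errors in Theorem~\ref{approx}.

\begin{lemma}\label{discrete}
Let $k$ be large, and let $Z,Z',z,w$ be as in Theorem~\ref{approx}. Let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of the quadratic form $\mathsf B(e)=\int_{B_{1/2}}|e\cdot Dw|^2$. Then
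\begin{gather}
2^{-\gamma k}+\int_{B_1}|Xw|^2\leq C\delta_k(Z),\label{d1}\\
\mathsf B(z)\leq C\big(\delta_k(Z)+\delta_k(Z')\big),\label{d2}\\
W_{k+3}(Z)\leq C\big(\delta_k(Z)+\lambda_1+\dots+\lambda_{n-2}\big).\label{d3}
\end{gather}
Moreover, for large $k$ the sequence $W_k(Z)$ is positive, decreasing and at most $A+1$.
\end{lemma}

\begin{proof}
The second difference of the sequence $2^{-\gamma k}$ is a positive constant times $2^{-\gamma k}$. Apply \eqref{convex} to $w-\ell$, with center $z$, and use \eqref{close} and \eqref{heights}. This gives
\[
\delta_k(Z')\geq c\,2^{-\gamma k}+c\int_{B_1(z)}|X_z(w-\ell)|^2-O(2^{-2\gamma k}).
\]
For large $k$ the last term is absorbed by the first. The case $Z'=Z$ is \eqref{d1}. Since $B_{1/2}\subset B_1(z)$, Lemma~\ref{twopoint} gives \eqref{d2}.

By \eqref{heights}, $W_{k+3}(Z)\leq\mathsf H(\frac14)-\mathsf H(\frac18)+C2^{-\gamma k}$. Apply Theorem~\ref{loj} with the $y$-axes along the first $n-2$ eigenvectors of $\mathsf B$. Together with \eqref{d1}, this gives \eqref{d3}.

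Finally, $W_k$ is eventually strictly decreasing by \eqref{d1}. Since $0\leq a_k\leq A+1$, its limit is zero.
\end{proof}

Use a nested dyadic grid of half-open cubes in $\R^{n+m}$, scaled so that the cubes of \emph{generation $k$} have diameter $2^{-k-1}$.

\begin{lemma}\label{stall}
For each integer $L\geq3$ there is $\eta=\eta(n,m,q,\alpha,L)\in(0,\frac12)$ with the following property. Say that $Z\in\cZ$ \emph{stalls at $k$} if
\[
W_{k+L}(Z)>(1-\eta)W_k(Z).
\]
If $k$ is large, depending also on $L$, then the points of a cube of generation $k$ that stall at $k$ meet at most $C_02^{(n-3)L}$ cubes of generation $k+L$, where $C_0=C_0(n,m)\geq1$. If $n=2$, there are no such points.
\end{lemma}

\begin{proof}
Let $S$ be the set of these points, and assume that it is non-empty. Put $M=\sup_SW_k\in(0,\infty)$, and choose $Z\in S$ with $W_k(Z)\geq M/2$. On $S$ we have
\[
\delta_k\leq W_k-W_{k+L}\leq\eta M .
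\]
By \eqref{d3},
\[
M/4\leq W_{k+L}(Z)\leq W_{k+3}(Z)\leq C(\eta M+\lambda_1+\dots+\lambda_{n-2}).
\]
If $\eta$ is small, this forces $n\geq3$ and $\lambda_{n-2}\geq cM$.

Let $V\subset P_Z$ be spanned by the first $n-3$ eigenvectors of $\mathsf B$. For $Z'\in S$, \eqref{d2} gives
\[
cM\op{dist}^2(z,V)\leq\mathsf B(z)\leq C\eta M .
\]
Also $|2^k(Z'-Z)-z|=O(E)$. So for small $\eta$ and large $k$, the set $S$ lies within $2^{-k-L}$ of the $(n-3)$-dimensional plane $Z+V$. The bound on the number of cubes follows.
\end{proof}

\begin{theorem}\label{decay}
Let $s\in(n-3,n-2]$, with $s=0$ if $n=2$. There are $L\geq3$ and $\mu\in(0,\min\{\gamma,1\})$, depending only on $n,m,q,\alpha,s$, with the following property. For each $A$ there are integers $k_J=k_0+JL$ and sets $\cE_J\subset\cZ_\alpha(A)$, $J\geq1$, such that:
\begin{itemize}
\item[(a)] $\cE_J$ meets $O(2^{sk_J-J})$ cubes of generation $k_J$;
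\item[(b)] if $Z\in\cZ_\alpha(A)\setminus\cE_J$, then $W_k(Z)=O(2^{-2\mu k})$ for $k_J\leq k\leq k_{J+1}$.
\end{itemize}
The implied constants may depend on $s$, but not on $J$. In particular, $\cH^s$-a.e.\ $Z\in\cZ_\alpha(A)$ lies in only finitely many of the sets $\cE_J$, and so satisfies $\limsup_k2^{2\mu k}W_k(Z)<\infty$.
\end{theorem}

\begin{proof}
Choose $L$ with $2^{n+m+1}C_02^{(n-3)L}\leq2^{sL-1}$. Take $\eta$ from Lemma~\ref{stall}, and take $k_0$ large. Let $\cE_J$ consist of the points that stall at $k_j$ for all but at most $J/L$ of the indices $j\in\{0,\dots,J-1\}$.

Outside $\cE_J$ we have $W_{k_J}\leq(A+1)(1-\eta)^{J/L}$. This gives (b), provided $\mu$ is so small that $1-\eta\leq2^{-2\mu L^2}$.

If $n=2$, then $\cE_J$ is empty. Let $n\geq3$. There are at most $2^J$ possibilities for the set of indices at which a point stalls. Fix one, and consider the points of $\cE_J$ with this set of indices. In passing from generation $k_j$ to generation $k_{j+1}$, the number of cubes they meet is multiplied by at most $C_02^{(n-3)L}$ if they stall at $k_j$, and by at most $2^{(n+m)L}$ otherwise. Since $\cZ$ is bounded, the number of cubes of generation $k_J$ meeting $\cE_J$ is at most
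\[
O(1)\cdot2^J\big(C_02^{(n-3)L}\big)^J\,2^{(n+m)J}=O(2^{(sL-1)J}).
\]
This is (a). The $s$-th powers of the diameters of these cubes sum to $O(2^{-J})$, so $\cH^s(\limsup_J\cE_J)=0$.
\end{proof}

\section{Uniqueness of tangent functions and the structure of the branch set}\label{sec:proof}

It remains to convert the decay of $W_k$ into convergence of the rescaled currents, and to identify the limit.

\begin{lemma}\label{limit}
Let $\alpha\neq2$, $\mu\in(0,\gamma)$, and let $k_*$ be large. Suppose that $Z\in\cZ_\alpha(A)$ satisfies
\begin{equation}\label{hyp}
W_k(Z)\leq B\,2^{-2\mu k}\qquad\text{for all }k\geq k_* .
\end{equation}
Then there is a local minimizer $\varphi^{(Z)}:P_Z\to\cA_q(P_Z^\perp)$, homogeneous of degree $\alpha$ and possibly zero, such that for $k\geq k_*$
\begin{equation}\label{rate}
\|\cG(u_k,\varphi^{(Z)})\|_{L^2(B_1)}+\big|h(Z,2^{-k})^{1/2}-\|\varphi^{(Z)}\|_{L^2(B_1)}\big|\leq C'2^{-\mu k}.
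\end{equation}
If moreover $Z'$ and $z$ are as in Theorem~\ref{approx}, and $Z'$ also satisfies \eqref{hyp}, then
\begin{equation}\label{transl}
\|\cG(\varphi^{(Z)}(\cdot+tz),\varphi^{(Z)})\|_{L^2(B_{1/4})}\leq C'2^{-\mu k}\qquad\text{for }|t|\leq\tfrac12 .
\end{equation}
Here $C'$ depends only on $n,m,q,\alpha,\mu,A,B$.
\end{lemma}

\begin{proof}
We have $\partial_t(t^{-\alpha}w_k(tx))=t^{-\alpha-1}(Xw_k)(tx)$ and $\delta_k\leq W_k$. So \eqref{d1} gives
\begin{equation}\label{homog}
\|\cG(t^{-\alpha}w_k(t\,\cdot),w_k)\|_{L^2(B_1)}\leq C'2^{-\mu k}\qquad\text{for }t\in[\tfrac12,1].
\end{equation}
By Lemma~\ref{lip}, the bounded functions $u_{k+1}$ and $2^\alpha u_k(\cdot/2)$ agree outside a set of measure $O(E^2)$. Combining this with \eqref{close} and \eqref{homog}, we get
\[
\|\cG(u_{k+1},u_k)\|_{L^2(B_1)}\leq C'2^{-\mu k}.
\]
Hence $u_k$ and $w_k$ converge in $L^2(B_1)$, at this rate, to a function $\varphi^{(Z)}$. It is locally minimizing by Lemma~\ref{basic}(d) and homogeneous by \eqref{homog}. We extend it to $P_Z$ by homogeneity.

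The second term in \eqref{rate} is estimated using \eqref{heights}. By \eqref{d2}, inequality \eqref{transl} holds with $w_k$ in place of $\varphi^{(Z)}$, and so it holds for $\varphi^{(Z)}$ as well.
\end{proof}

The \emph{spine} of a homogeneous function is the largest linear subspace along which it is translation invariant. We recall the proof of a well-known classification.

\begin{lemma}\label{spine}
Let $\varphi:\R^n\to\cA_q$ be a non-zero local minimizer, homogeneous of degree $\alpha>1$. Then its spine has dimension at most $n-2$. If equality holds, then $\alpha$ and $\varphi$ are as in Theorem~\ref{main}{\rm(i),(ii)}.
\end{lemma}

\begin{proof}
The singular set of $\varphi$ is invariant under dilations and under translations along the spine. If the spine had dimension at least $n-1$, the singular set would be empty by (F4). The sheets would then be harmonic functions of one variable, hence affine. This is impossible, since $\alpha>1$ and $\varphi\not\equiv0$.

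If the spine is $\{r=0\}$, then by (F4) there are no singular points outside it. Each local sheet is harmonic, homogeneous and independent of $y$, so it equals $\op{Re}(c\,r^\alpha e^{i\alpha\theta})$ for a unique $c\in\mathbb C^m$. Continuation around the axis replaces $c$ by $e^{2\pi i\alpha}c$, and it permutes the sheets, preserving their multiplicities. There are at most $q$ sheets and some $c$ is non-zero, so $e^{2\pi i\alpha}$ has finite order $q_Z\leq q$. This is (i). Grouping the sheets into orbits gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{structure}{\rm(a)}]
Fix $q$, and fix $s$ as in Theorem~\ref{decay}. We show that (i)--(iv) hold at $\cH^s$-a.e.\ point of $\cB^{(\neq2)}$ of density $q$. Since $q$ and $s$ are arbitrary, this proves the assertion about $\Sigma$. The last assertion of Theorem~\ref{main} then follows from Theorem~\ref{freq}.

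\emph{Step 1: the limit is non-zero and has degree $\cN(Z)$.} For $\alpha\in(1,\infty)\setminus\{2\}$, let $\mu(\alpha)$ be the exponent in Theorem~\ref{decay}. Countably many of the intervals $[\alpha,\alpha+\mu(\alpha))$ cover $(1,\infty)\setminus\{2\}$. Indeed, the union of their interiors is already the union of countably many interiors. The points left over are left endpoints of pairwise disjoint intervals, so they form a countable set.

Fix such a countable family. For each of its left endpoints $\alpha$ and each $A$, discard the $\cH^s$-null set given by Theorem~\ref{decay}. Let $Z\in\cB^{(\neq2)}$ be a remaining point of density $q$, and choose an interval $[\alpha,\alpha+\mu)$ of the family that contains $\cN(Z)$. By \eqref{growth}, $Z\in\cZ_\alpha(A)$ for some $A$. So \eqref{hyp} holds for some integers $B$ and $k_*$.

If $\varphi^{(Z)}$ were zero, \eqref{rate} would give $I(Z,2^{-k})\leq C'2^{-2(\alpha+\mu)k}$. This contradicts the lower bound in \eqref{growth}, because $\cN(Z)<\alpha+\mu$. So $\varphi^{(Z)}\not\equiv0$, and $h(Z,2^{-k})$ has a positive limit. The upper bound in \eqref{growth} now forces $\cN(Z)=\alpha$.

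\emph{Step 2: the limit is cylindrical.} The remaining points form a countable union of sets $S$, on each of which $\alpha,A,B,k_*$ are fixed. Let $Z\in S$, and suppose that $Z_j\in S\setminus\{Z\}$, $Z_j\to Z$ and $(Z_j-Z)/|Z_j-Z|\to e$. Then $e\in P_Z$ by the height bound. Apply \eqref{transl} with $Z'=Z_j$, choosing $k$ so that $2^k|Z_j-Z|\in(\frac14,\frac12]$, and let $j\to\infty$. By homogeneity, we conclude that $e$ lies in the spine of $\varphi^{(Z)}$.

It follows that the points of $S$ whose spine has dimension $d$ lie on countably many $d$-dimensional Lipschitz graphs. To see this, note that for each such $Z$ there are a $d$-plane $V$ from a fixed countable dense family and an integer $i$ with the following property: every chord from $Z$ to $S\cap\mathbf B_{1/i}(Z)$ makes an angle less than $\pi/4$ with $V$. Points with the same $V$ and $i$, in a set of diameter less than $1/i$, lie on one Lipschitz graph over $V$.

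By Lemma~\ref{spine}, we always have $d\leq n-2$. This proves Corollary~\ref{structure}(a). The points with $d\leq n-3$ form an $\cH^s$-null set. At the other points, Lemma~\ref{spine} gives (i) and (ii).

\emph{Step 3: proof of {\rm(iii)} and {\rm(iv)}.} Write $\varphi=\varphi^{(Z)}$. Given $R\geq1$ and a small $\rho$, choose $k$ with $2^{-k-1}<R\rho\leq2^{-k}$. Any Lipschitz approximation of $\eta_{Z,\rho\#}T$ over $B_R$ agrees with the corresponding rescaling of $f_k$ outside a set whose measure tends to zero with $\rho$. So, after division by $\rho^{\alpha-1}$, it tends in measure to $\varphi$, by \eqref{rate}. Likewise, Lemma~\ref{lip} and \eqref{rate} give
\[
\rho^{1-\alpha}\widehat E(Z,\rho)\to\omega_n^{-1/2}\|\varphi\|_{L^2(B_1)}>0 .
\]
This proves (iii).

For (iv), take $R=1$ and rescale by $2^k$. The graph of $\varphi$ becomes the graph of $E\varphi$. The parts of the two integrals that lie over $K_k$ are at most $CE^2\int_{B_1}\cG(u_k,\varphi)^2$. Over $B_1\setminus K_k$ both integrands are at most $C'E^2$, because $\op{spt}T_k$ has height $O(E)$ and projects onto $B_6$. The measure of this set, and the mass above it, are $O(E^2)$. By \eqref{rate}, the sum of the rescaled integrals is at most $C'E^22^{-2\mu k}$. Scaling back gives (iv) with $\mu_Z=\mu$.
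\end{proof}

\begin{proof}[Proof of Corollary~\ref{structure}{\rm(b)}]
By compactness and the monotonicity formula, $K\subset\cZ_{\alpha'}(A')$ for some $A'$. As in the proof of Theorem~\ref{approx}, $P_Z$ depends continuously on $Z\in K$. Hence so do $N_Z(\rho)$ and $I(Z,\rho)$, for fixed small $\rho$.

Let $Z_0\in K$ with $\alpha=\cN(Z_0)<2$. Let $S$ be the set of points of $K$ of frequency $\alpha$ in a small neighborhood of $Z_0$. We first show that $\cH^{n-2}(S)<\infty$.

Take $s=n-2$ in Theorem~\ref{decay}. By Theorem~\ref{freq} and the continuity just noted, \eqref{growth} holds with $\varepsilon=\mu$ and a single $A$ on all of $S$. Enlarging $A$, we have $S\subset\cZ_\alpha(A)$. Put $S_J=S\setminus\bigcup_{j\geq J}\cE_j$. On $S_J$, \eqref{hyp} holds with $k_*=k_J$ and with $B$ independent of $J$. For large $J$, \eqref{growth} and \eqref{rate} therefore give
\[
\|\varphi^{(Z)}\|_{L^2(B_1)}\geq\tfrac12A^{-1/2}\,2^{-\mu k_J/2}\qquad\text{for }Z\in S_J .
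\]
So for $k\geq k_J$, the normalized function $\varphi^{(Z)}/\|\varphi^{(Z)}\|_{L^2(B_1)}$ satisfies \eqref{transl} with a right side that tends to zero uniformly as $J\to\infty$.

By Lemma~\ref{basic}(d), these normalized functions lie in a compact family of non-zero homogeneous minimizers. By Lemma~\ref{spine}, each member has a spine of dimension at most $n-2$. Hence there is $J_0$ such that the following holds for $J\geq J_0$ and $Z\in S_J$: all chords from $Z$ to points of $S_J$ in the same cube of generation $k_J$ make an angle less than $\pi/8$ with a single $(n-2)$-plane $V_Z$.

Sorting the points according to $V_Z$, we cover the part of $S_J$ in such a cube by $C(n,m)$ graphs with Lipschitz constant $1$. This part therefore has measure at most $C2^{-(n-2)k_J}$. Since $S_{J+1}\setminus S_J\subset\cE_J$, Theorem~\ref{decay}(a) gives
\[
\cH^{n-2}(S)\leq\cH^{n-2}(S_{J_0})+\sum_{J\geq J_0}O(2^{-J})<\infty .
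\]

Now let $1=\alpha_0<\dots<\alpha_N=2$ be the fractions in $[1,2]$ with denominator at most $q$. By upper semicontinuity, the sets $K^i=K\cap\{\alpha_i\leq\cN<\alpha_{i+1}\}$, $0\leq i<N$, are locally compact. We have shown that $K\cap\{\cN=\alpha_i\}$ has locally finite measure in some open set $V_i$ containing it. The rest of $K^i$ is $\cH^{n-2}$-null by Theorem~\ref{main}(i). In view of part (a), the sets $K^i\cap V_i$ and $K^i\setminus V_i$ give the required decomposition.
\end{proof}

\end{document}
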